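# The sharp-interface limit of the vector Allen–Cahn equation in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Michael–Simon type inequality for the Allen–Cahn energy of an arbitrary vector-valued map. It replaces the monotonicity formula, which is unavailable for systems. For potentials with finitely many nondegenerate wells, in every dimension, we deduce clearing-out, rectifiability of limit interfaces, and a global motion law that needs no energy-convergence hypothesis. The law contains an internal tangential stress. We show that this stress can make stationary interfaces non-minimal, and that it vanishes for well-prepared data as long as a calibrated classical flow exists. We also prove the modified De Giorgi conjecture on the Willmore functional in all dimensions.

## 1. Introduction

Let $n\ge2$ and let $W\in C^3(\mathbb R^m;[0,\infty))$ satisfy:

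**(W)** The set of wells $\mathcal A=\{W=0\}$ is finite and nonempty, $D^2W>0$ on $\mathcal A$, and $D^2W\ge cI$ outside a ball, for some $c>0$.

The last condition is harmless for uniformly bounded maps, since $W$ can be changed far away. We study the limit $\varepsilon\to0$ in
$$\partial_tu=\Delta u-\varepsilon^{-2}\nabla W(u).\tag{1.1}$$

### Previous results

In one space dimension, Fusco [16] constructs layered stationary solutions of this system and derives the law of motion of the layers. In higher dimensions the basic questions are whether the layers converge to hypersurfaces and how those move.

For scalar equations this was settled by Ilmanen [20] and Hutchinson–Tonegawa [19]. Their monotonicity formulas rest on Modica's inequality $|\nabla u|^2\le2W(u)$ [24], which fails for systems [26]. The vector case is raised in [20, §13]. The best previous results known to me are the following.

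- **Dimension two.** Bethuel [7] proved clearing-out, rectifiability and stationarity for critical points. Dai, Fu, Wang and Wang [10] obtained a parabolic counterpart. It gives a law for the limiting energy but does not identify the velocity of the phase boundaries. Both proofs use planar arguments.
- **Conditional convergence.** Laux–Simon [21] obtain multiphase mean curvature flow, assuming that the energies converge to the interfacial energy of the limit partition.
- **Special potentials.** Fischer–Marveggio [15] justify the formal asymptotics of Bronsard–Reitich [8] before singularities, for a restricted class of potentials. Laux–Takasao [22] obtain a Brakke flow for a weakly coupled, $\varepsilon$-dependent potential.
- **Entire solutions.** The general monotonicity formula gives energy growth at least $R^{n-2}$. For $n\ge3$ the optimal rate $R^{n-1}$ was known under additional hypotheses, such as minimality [1].
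- **The Willmore functional.** Röger–Schätzle [25] proved the modified De Giorgi conjecture for $n=2,3$.

### Results

For $\Omega\subset\mathbb R^n$ open and $u\in C^2(\Omega;\mathbb R^m)$, set
$$e=\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\qquad f=\varepsilon\Delta u-\frac{\nabla W(u)}\varepsilon,\qquad \mu_u=e\,dx,\qquad \alpha_u=\frac{|f|^2}\varepsilon\,dx,$$
$$M=\varepsilon(\partial_iu\cdot\partial_ku)_{i,k},\qquad F=-(f\cdot\partial_iu)_i,\qquad \mathcal Q(\varphi)=\int|\nabla\varphi|^2d\mu_u+\int\varphi^2d\alpha_u .$$
Direct computation gives
$$\operatorname{div}(eI-M)=F,\qquad 2F\cdot X\le \varepsilon^{-1}|f|^2+X\cdot MX\quad(X\in\mathbb R^n).\tag{1.2}$$
For a sequence $(u_j,\varepsilon_j)$ we write $\mu_j,\alpha_j,M_j,F_j$.

**Theorem 1 (diffuse Michael–Simon inequality).** *There is $C=C(n,W)$ such that, for all $\varepsilon>0$, all $u\in C^2(\Omega;\mathbb R^m)$ and all Lipschitz $\varphi$ with compact support in $\Omega$,*
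$$\int\varphi^2d\mu_u\le C\Big(\varepsilon^2+\mu_u(\{\varphi\ne0\})^{\frac2{n-1}}\Big)\mathcal Q(\varphi).$$

Write $P_r(x,t)=B_r(x)\times(t-r^2,t]$.

**Theorem 2 (clearing-out).** *For each $L$ there are $\eta,c,C>0$, depending on $n,W,L$, with the following property. Let $r\ge\varepsilon$ and let $u$ solve (1.1) in $P_r$, with $|u|\le L$ and $\iint_{P_r}e\le\eta r^{n+1}$. Then for some well $a$,*
$$|u-a|+\varepsilon|\nabla u|\le C\exp(-cr/\varepsilon)\quad\text{in }P_{r/4}.$$
*In particular, for $\varepsilon=1$, every nonconstant bounded entire stationary solution satisfies $\liminf_{R\to\infty}R^{1-n}\mu_u(B_R)>0$.*

We call $(\mu,\Xi,H)$ a **stressed interface** if, for a constant $c_0=c_0(n,W)>0$:

- $\mu=\theta\,\mathcal H^{n-1}\llcorner\Sigma$, where $\Sigma$ is countably $(n-1)$-rectifiable with unit normal $\nu$, and $\theta\ge c_0$;
- $\Xi$ is a symmetric matrix field with $\Xi\ge0$, $\Xi\nu=0$ and $\operatorname{tr}\Xi\le1-c_0$;
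- $H\in L^2_{\rm loc}(\mu)$ and $\operatorname{div}\big((I-\nu\otimes\nu-\Xi)\mu\big)=H\mu$.

When $\Xi=0$, this is a rectifiable varifold with mean curvature $H$.

**Theorem 3 (rectifiability).** *Let $\varepsilon_j\to0$ and let $\mu_j+\alpha_j$ be locally uniformly bounded. Along a subsequence,*
$$\mu_j\rightharpoonup\mu,\qquad\alpha_j\rightharpoonup\alpha,\qquad M_j\rightharpoonup(\nu\otimes\nu+\Xi)\mu,\qquad F_j\rightharpoonup H\mu,$$
*where $(\mu,\Xi,H)$ is a stressed interface and $|H|^2\mu\le\alpha$. If the $u_j$ are uniformly bounded stationary solutions, then $H=0$, one can take $\Sigma=\operatorname{spt}\mu$, and $\operatorname{dist}(u_j,\mathcal A)\to0$ locally uniformly off $\Sigma$.*

Let $d_a(z)$ be the distance from the well $a$ to $z$ in the metric $\sqrt{2W}\,|dz|$. The surface tensions are $\sigma_{ab}=d_a(b)$.

**Theorem 4 (motion law).** *Let $\Omega$ be an open set or a flat torus. Let $u_j$ solve (1.1) in $\Omega\times(0,\tau)$, with $\varepsilon_j\to0$, $|u_j|\le L$ and $\sup_t\mu_{j,t}(\Omega)\le L$. Along a subsequence, $\mu_{j,t}\rightharpoonup\mu_t$ for every $t$, and $u_j\to\sum_a a\chi_a$ in $L^1_{\rm loc}$, where $(\chi_a)$ is a space-time $BV_{\rm loc}$ partition. Put $\mu=\mu_t\,dt$ and $\Gamma=\operatorname{spt}\mu$. There are fields $\Xi$ and $H\in L^2_{\rm loc}(\mu)$ such that:*

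1. *The convergence of $u_j$ is locally uniform off $\Gamma$. Every time slice $\Gamma_t$ has locally finite $\mathcal H^{n-1}$ measure.*
2. *For a.e. $t$, $(\mu_t,\Xi(\cdot,t),H(\cdot,t))$ is a stressed interface with $\Sigma=\Gamma_t$.*
3. *For $0\le\varphi\in C^1_c$ and $0<t_1<t_2<\tau$,*
$$\int\varphi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\varphi+\nabla\varphi\cdot H-\varphi|H|^2\big)\,d\mu_t\,dt.$$
4. *The phases move with velocity $H$, that is, $\partial_t\chi_a+H\cdot\nabla\chi_a=0$.*
5. *For a.e. $t$, $\theta^2(1-\operatorname{tr}\Xi)\ge\sigma_{ab}^2$ a.e. on the reduced boundary $I_{ab}(t)$ between phases $a$ and $b$.*

Statement 3 is Brakke's inequality. By statement 5, $\Xi=0$ wherever an interface has its optimal density $\sigma_{ab}$.

Next consider a classical multiphase mean curvature flow $(\bar\chi_a)$ on $\mathbb T^n\times[0,\tau]$, with tensions $\sigma_{ab}$ and interfaces $\bar I_{ab}(t)$. We assume that its topology does not change, so every space-time component of a phase reaches $t=0$.

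Following [14], call this flow **calibrated** if there are vector fields $\zeta_a\in C^1$ and $Y\in C^0_tC^1_x$ as follows. For $a\ne b$, the field $\zeta=(\zeta_a-\zeta_b)/\sigma_{ab}$ equals the unit normal from $a$ to $b$ on $\bar I_{ab}$, and
$$|\zeta|\le1-cd^2,\qquad |D_t\zeta+(\nabla Y)^{\mathsf T}\zeta|+|Y\cdot\zeta+\operatorname{div}\zeta|\le Cd,\qquad|\zeta\cdot D_t\zeta|\le Cd^2.\tag{1.3}$$
Here $D_t=\partial_t+Y\cdot\nabla$ and $d=\min\{1,\operatorname{dist}(\cdot,\bar I_{ab}(t))\}$. For tensions admissible in the sense of [14], regular planar networks [14, Theorem 6] and regular double bubbles in $\mathbb R^3$ [18] are calibrated. Such compact configurations can be placed in a large torus.

**Theorem 5 (well-prepared data).** *Let $(\bar\chi_a)$ be calibrated. Let $u_j$ be uniformly bounded solutions of (1.1) on $\mathbb T^n$, with $\varepsilon_j\to0$ and*
$$u_j(\cdot,0)\to\sum_a a\bar\chi_a(\cdot,0)\ \text{ in }L^1,\qquad\mu_{j,0}(\mathbb T^n)\to\sum_{\{a,b\}}\sigma_{ab}\mathcal H^{n-1}(\bar I_{ab}(0)).$$
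*Then $u_j\to\sum_a a\bar\chi_a$ in $L^1(\mathbb T^n\times(0,\tau))$, and $\mu_{j,t}\,dt\rightharpoonup\sum\sigma_{ab}\mathcal H^{n-1}\llcorner\bar I_{ab}(t)\,dt$.*

Under an energy bound alone, $\Xi$ cannot be removed.

**Theorem 6 (counterexamples).** *Let $W(v,z)=\frac14(1-v^2-|z|^2)^2+\frac18|z|^2$ on $\mathbb R\times\mathbb C$. There are uniformly bounded sequences of solutions, with bounded energy and $\varepsilon_j\to0$, of the following two kinds.*

*(a) Stationary solutions in a domain of $\mathbb R^3$ whose limit interface is a smooth surface with nowhere vanishing mean curvature.*

*(b) Solutions in $\mathbb R^2\times(0,\infty)$ whose limit phase starts as a disc but does not shrink by curvature on any interval $(0,\tau)$.*

**Theorem 7 (modified De Giorgi conjecture).** *Let $m=1$, $W=\frac14(1-u^2)^2$ and $\sigma=\int_{-1}^1\sqrt{2W}$. In every dimension, the limit in Theorem 3 has $\Xi=0$ and $\theta\in\sigma\mathbb N$ a.e. Consequently, if $\partial E\cap\Omega$ is $C^2$ and $u_j\to2\mathbf 1_E-1$ in $L^1_{\rm loc}$, then*
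$$\liminf_j(\mu_j+\alpha_j)(\Omega)\ge\sigma\int_{\partial E\cap\Omega}(1+|H_{\partial E}|^2)\,d\mathcal H^{n-1}.$$

The matching upper bound is due to Bellettini–Paolini [6].

### Method

Section 2 adapts the heat-flow method of Gennaioli–Rindler [17] and its entropy form due to De Philippis–Gennaioli–Pigati–Rindler [11]. That method gave the anisotropic Michael–Simon inequality [11, 13].

The inequality of [11] concerns measures already carried by a lower-dimensional set and satisfying a uniform pointwise rank condition. The diffuse stress $eI-M$ has neither property. We use a bounded entropy, restore the rank condition by correcting the stress and averaging it at scale $\varepsilon$, and use the nonlinearity to obtain concentration at that scale.

I do not determine whether $\Xi$ can arise from well-prepared data after the first singularity.

## 2. An almost monotone quantity

Fix $\gamma\in(0,1]$. Let $k_t$ be the heat evolution of the probability density proportional to $\exp(-\gamma|x|)$. Then $|\nabla k_t|\le\gamma k_t$. Eigenvalues of symmetric matrices are ordered $\lambda_1\le\dots\le\lambda_n$.

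**Proposition 2.1.** *Let $\rho_0\ge0$ have compact support and integral $N\in(0,\infty)$. Let $T_0$ be a symmetric matrix field with $-\rho_0I\le T_0\le\rho_0I$. Put $\rho=k_t*\rho_0$ and $T=k_t*T_0$. Suppose that for some $\kappa>0$ and all $t\ge1$,*
$$\lambda_2(T)\ge\kappa\rho,\qquad\int\frac{|\operatorname{div}T|^2}\rho\,dx\le D .$$
*Then for all $\delta,\eta>0$,*
$$\int_{\{\rho(\cdot,1)\ge\delta\}}\rho(x,1)\,dx\le\eta N+C(n,\kappa,\delta,\eta)\big(1+N^{\frac2{n-1}}\big)D.$$

*Proof.* Locally uniformly in $t$, the function $\rho$ decays exponentially, and every derivative of $\rho$ and $T$ is bounded by a multiple of $\rho$. This justifies all integrations by parts below. Put $S=T/\rho$ and $s=\nabla\log\rho$.

*Step 1: an integrable error.* Since $\rho$ and $T$ solve the heat equation,
$$(\partial_t-\Delta)(\rho|S|^2)=-2\rho|\nabla S|^2 .$$
As $|S|^2\le n$, we get $\int_1^\infty\!\int\rho|\nabla S|^2\le nN/2$. Also $Ss=\rho^{-1}\operatorname{div}T-\operatorname{div}S$. Hence
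$$\mathcal D(t):=\int\rho\,(|\nabla S|^2+|Ss|^2)\,dx\quad\text{satisfies}\quad\int_1^t\mathcal D\le C(N+tD).\tag{2.1}$$

*Step 2: the degenerate direction.* Choose $\chi\in C_c^\infty((-\kappa/2,\kappa/2);[0,1])$ equal to $1$ on $[-\kappa/4,\kappa/4]$. Where $\lambda_1(S)<\kappa/2$, this eigenvalue is simple, with spectral gap at least $\kappa/2$. There let $w$ be $\chi(\lambda_1(S))$ times a unit eigenvector. Elsewhere let $w=0$.

Locally $w$ is smooth after a choice of sign, and $|\nabla w|\le C|\nabla S|$. All expressions below are independent of that sign. We have
$$0\le|s|^2-(w\cdot s)^2\le C|Ss|^2,\qquad|s\cdot(w\cdot\nabla)w|\le C|\nabla S||Ss|.\tag{2.2}$$
Indeed, where $|\lambda_1|\ge\kappa/4$ we have $|s|\le4|Ss|/\kappa$. Elsewhere $w$ is a unit field, so $(w\cdot\nabla)w\perp w$, and the component of $s$ orthogonal to $w$ has length at most $|Ss|/\kappa$.

The field $Z=(\operatorname{div}w)w-(w\cdot\nabla)w$ satisfies
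$$\operatorname{div}(w\otimes w)=Z+2(w\cdot\nabla)w,\qquad|\operatorname{div}Z|=\big|(\operatorname{div}w)^2-\operatorname{tr}((\nabla w)^2)\big|\le C|\nabla S|^2.\tag{2.3}$$

*Step 3: a bounded entropy.* Choose a smooth nondecreasing $G$ with $G=1$ on $[\log\delta,\infty)$, $G=0$ on $(-\infty,-\ell]$ and $|G'|+|G''|\le\eta$. Here $\ell=\ell(\delta,\eta)$. Evaluate $G$ and its derivatives at $\log(\sqrt t\,\rho)$, and put $\Theta(t)=\int\rho G\,dx$. Then
$$\Theta'=\frac1{2t}\int\rho G'-\int\rho(G'+G'')|s|^2.$$
Integrating the divergence of $\rho G'(w\otimes w)s$ gives
$$\int\rho(G'+G'')(w\cdot s)^2=-\int\rho G'\,w\cdot(D^2\log\rho)w-\int\rho G'\,s\cdot\operatorname{div}(w\otimes w).$$
The function $\log\rho+|x|^2/4t$ is convex, being the logarithm of a Laplace transform. So $D^2\log\rho\ge-I/2t$, and the first term on the right is at most $\frac1{2t}\int\rho G'$. With (2.2) and (2.3) we obtain
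$$\Theta'\ge\int\rho G'\,s\cdot Z-C\eta\mathcal D.$$

Now $\rho G's=\nabla\Psi(\rho)$, where $\Psi(p)=\int_0^pG'(\log(\sqrt t\,p'))\,dp'\in[0,\eta p]$. One more integration by parts and (2.3) give
$$\Theta'\ge-C\eta\mathcal D .$$

Finally, $\sqrt t\,\rho\le Nt^{-(n-1)/2}$. Thus $\Theta(t_*)=0$ for $t_*=1+(N\exp\ell)^{2/(n-1)}$. By (2.1), $\Theta(1)\le C(n,\kappa)\,\eta\,(N+t_*D)$. Renaming $\eta$ proves the proposition. ∎

## 3. Proof of Theorem 1

By scaling we take $\varepsilon=1$. By (W) there is a compact set $K\subset\{W>0\}$ such that
$$D^2W\ge cI,\qquad|\nabla W|^2\ge cW\qquad\text{outside }K.$$
Near the wells this is Taylor's formula. Near infinity, the restriction $h$ of $W$ to a ray eventually satisfies $h'\ge1$ and $(h'^2)'\ge2ch'$, which gives the second inequality. We write $\mathbf 1_K$ for $\mathbf 1_K(u)$.

**Lemma 3.1.** *For every compactly supported Lipschitz $\psi$,*
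$$\mathcal I:=\int\psi^2(e+|D^2u|^2)\le C\int\psi^2\mathbf 1_K+C\mathcal Q(\psi).$$

*Proof.* Expand $|f|^2=|\Delta u-\nabla W(u)|^2$ and integrate the cross term by parts. Young's inequality gives
$$\int\psi^2\Big(|\Delta u|^2+\tfrac12|\nabla W(u)|^2+2\sum_i\partial_iu\cdot D^2W(u)\partial_iu\Big)\le C\mathcal Q(\psi).$$
We also have the standard estimate $\int\psi^2|D^2u|^2\le C\int(\psi^2|\Delta u|^2+|\nabla\psi|^2|\nabla u|^2)$. Therefore
$$\mathcal I\le C\int\psi^2\mathbf 1_K(1+|\nabla u|^2)+C\mathcal Q(\psi).\tag{3.1}$$

The bounded map $b(z)=z/\sqrt{1+|z|^2}$ has positive definite differential. Hence
$$c\int\psi^2\mathbf 1_K|\nabla u|^3\le\int\psi^2|\nabla u|\,\nabla(b(u)):\nabla u=-\int b(u)\cdot\operatorname{div}(\psi^2|\nabla u|\nabla u)\le C(\mathcal I+\mathcal Q(\psi)).$$
Insert $|\nabla u|^2\le\beta|\nabla u|^3+\beta^{-2}$ into (3.1), and choose $\beta$ small enough to absorb $\mathcal I$. ∎

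Since $\mathbf 1_K\le CW$, for general $\varepsilon$ the lemma gives
$$\int\psi^2(e+\varepsilon^3|D^2u|^2)\le C\int\psi^2\frac{W(u)}\varepsilon+C\varepsilon^2\mathcal Q(\psi).\tag{3.2}$$

Put $V=\mu_u(\{\varphi\ne0\})$. We may assume $V>0$. Multiply $\varphi$ by a constant so that $\int\varphi^2e=V$. Set
$$q=\varphi^2|f|^2+|\nabla\varphi|^2e,\qquad Q=\int q=\mathcal Q(\varphi).$$
We must show that $V\le C(1+V^{2/(n-1)})Q$, so we may assume $Q\le V$. Define
$$\rho_0=\varphi^2e+q,\qquad T_0=\varphi^2(eI-M)+qI.$$
Then $N\le2V$. Since $0\le M\le2eI$, we have $-\rho_0I\le T_0\le\rho_0I$.

**The rank condition.** Apply Lemma 3.1 with $\psi(y)=\varphi(y)\,k_t(x-y)^{1/2}$. We have $|\nabla\psi|^2\le k_t(2|\nabla\varphi|^2+\gamma^2\varphi^2/2)$. Fix $\gamma=\gamma(n,W)$ so small that the last term can be absorbed. This gives
$$k_t*(\varphi^2e)\le C\,k_t*(\varphi^2W(u)+q).$$
The trace of $eI-M$ on any two-dimensional plane is at least $2e-|\nabla u|^2=2W(u)$. Consequently, for some $\kappa=\kappa(n,W)>0$,
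$$2\lambda_2(T)\ge\lambda_1(T)+\lambda_2(T)\ge2k_t*(\varphi^2W(u)+q)\ge2\kappa\rho .$$

**The divergence.** By (1.2),
$$\operatorname{div}T=k_t*\big(\varphi^2F+2\varphi(eI-M)\nabla\varphi\big)+\nabla k_t*q.$$
Thus $|\operatorname{div}T|\le Ck_t*\sqrt{\rho_0q}\le C\sqrt{\rho\,(k_t*q)}$. Proposition 2.1 therefore applies with $D=CQ$.

**Concentration at unit scale.** Choose $g\in C_c^\infty(\{W>0\})$ equal to $1$ on $K$, and put $v=\varphi\,g(u)$. Then
$$V\le C\int v^2+CQ,\qquad v^2+|\nabla v|^2\le C\rho_0,\qquad|\{v\ne0\}|\le CV,$$
where the first inequality is Lemma 3.1.

Tile $\mathbb R^n$ by unit cubes $J$. Since $k_1$ is bounded below on bounded sets,
$$\|v\|_{H^1(J)}^2\le C\int_J\rho_0\le C\inf_J\rho(\cdot,1).$$
If this infimum is at least $\delta$, use $\int_Jv^2\le C\int_J\rho(\cdot,1)$. Otherwise Sobolev's inequality gives
$$\int_J|v|^{2+4/n}\le C\delta^{2/n}\int_J\rho_0,$$
and we use $v^2\le\beta^2\mathbf 1_{\{v\ne0\}}+\beta^{-4/n}|v|^{2+4/n}$. Summing over the cubes yields
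$$V\le C\big(\beta^2+\beta^{-4/n}\delta^{2/n}\big)V+C\int_{\{\rho(\cdot,1)\ge\delta\}}\rho(\cdot,1)+CQ.$$
Choose $\beta$ small, then $\delta$ small, and apply Proposition 2.1 with $\eta$ small. We obtain $V\le\frac12V+C(1+V^{2/(n-1)})Q$. ∎

## 4. Proof of Theorem 2

We use a decay iteration of the kind introduced by Bethuel [7]. For solutions of (1.1) we have $f=\varepsilon\partial_tu$ and
$$\partial_te+\operatorname{div}F=-\varepsilon|\partial_tu|^2.\tag{4.1}$$
Hence, for any cutoff $\varphi(x,t)$,
$$\frac d{dt}\int\varphi^2d\mu_u+\frac12\int\varphi^2d\alpha_u\le\int(4|\nabla\varphi|^2+2\varphi\,\partial_t\varphi)\,d\mu_u.\tag{4.2}$$

Scale to $\varepsilon=1$, and put $\mathcal E(z,s)=s^{-n-1}\iint_{P_s(z)}e$. By (4.2), during the time interval of $P_{s/2}(z)$, both $\sup_t\mu_u(B_{3s/4})$ and $\int\alpha_u(B_{3s/4})\,dt$ are at most $Cs^{n-1}\mathcal E(z,s)$.

Apply Theorem 1 at each time, with a cutoff between $B_{s/2}$ and $B_{3s/4}$. Integrating in time gives
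$$\mathcal E(z,s/2)\le C\Big(s^{-2}+\mathcal E(z,s)^{\frac2{n-1}}\Big)\mathcal E(z,s).$$
So there are $R_0\ge1$ and $\eta_0>0$ such that $\mathcal E(z,s/2)\le\mathcal E(z,s)$ whenever $s\ge R_0$ and $\mathcal E(z,s)\le\eta_0$.

For $z\in P_{r/2}$ we have $\mathcal E(z,r/2)\le2^{n+1}\eta$. For small $\eta$, repeated halving gives the same bound at a radius in $[1/2,R_0)$. Thus $\iint_{P_{1/2}(z)}W(u)\le C\eta$.

Interior parabolic estimates make $u$ uniformly Hölder continuous on $P_{1/4}(z)$. Therefore $\operatorname{dist}(u(z),\mathcal A)$ is as small as we wish when $\eta$ is small. By connectedness, $u$ stays near a single well $a$ in $P_{r/2}$.

There $(\partial_t-\Delta)|u-a|^2\le-c|u-a|^2$. Comparison with exponential barriers gives $|u-a|\le C\exp(-cr)$ in $P_{3r/8}$. Interior estimates give the gradient bound in $P_{r/4}$.

If an entire stationary solution satisfied $\mu_u(B_R)\le\eta R^{n-1}$ along a sequence $R\to\infty$, this estimate would force $\nabla u\equiv0$. ∎

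## 5. Proof of Theorem 3

We use the following result.

**Rectifiability criterion** [3, Proposition 3.1], extending [12]. *Let $\mathbf T$ be a matrix-valued Radon measure whose divergence is a Radon measure. Suppose that, $|\mathbf T|$-a.e., the polar $d\mathbf T/d|\mathbf T|$ has rank at least $\ell$ and $|\mathbf T|$ has positive upper $\ell$-density. Then $|\mathbf T|$ is absolutely continuous with respect to $\mathcal H^\ell$ restricted to a countably $\ell$-rectifiable set.*

**Lemma 5.1.** *Let $\lambda$ be a Radon measure in an open subset of $\mathbb R^d$. Let $X\in L^1_{\rm loc}(\lambda;\mathbb R^d)$ be such that $\operatorname{div}(X\lambda)$ is a Radon measure. Let $\Sigma$ be $(d-1)$-rectifiable, with $\mathcal H^{d-1}\llcorner\Sigma=h\lambda$ locally finite. Then $X$ is tangent to $\Sigma$ at $\mathcal H^{d-1}$-a.e. point.*

*Proof.* Almost every $x\in\Sigma$ is a $\lambda$-Lebesgue point of $h$ and $X$, has $h(x)>0$, has a tangent plane, and satisfies $|\operatorname{div}(X\lambda)|(B_r(x))=O(\lambda(B_r(x)))$.

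At such a point, the blow-ups of $X\lambda$ with normalization $r^{1-d}$ converge to $h(x)^{-1}X(x)\,\mathcal H^{d-1}\llcorner T_x\Sigma$. Their divergences have local mass $O(r)$. The limit is therefore divergence free, which forces $X(x)\in T_x\Sigma$. ∎

Pass to a subsequence with $\mu_j\rightharpoonup\mu$, $\alpha_j\rightharpoonup\alpha$, $M_j\rightharpoonup A\mu$ and $W(u_j)/\varepsilon_j\rightharpoonup\omega\mu$, and with $F_j$ weakly convergent. Then
$$A\ge0,\qquad\tfrac12\operatorname{tr}A+\omega=1,\qquad\omega\ge c_0/2,\tag{5.1}$$
where the last inequality follows from (3.2).

The inequality in (1.2) passes to the limit for each constant vector $X$. Taking $|X|$ large shows that the limit of $F_j$ vanishes on $\mu$-null sets, so it has the form $H\mu$. With $\mathfrak a=d\alpha/d\mu$, we get
$$\operatorname{div}((I-A)\mu)=H\mu,\qquad 2H\cdot X-X\cdot AX\le\mathfrak a\quad\text{for all }X,\ \mu\text{-a.e.}\tag{5.2}$$

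**Lower density.** Theorem 1 gives, in the limit,
$$\mu(B_r)\le C\mu(B_{2r})^{\frac2{n-1}}\big(r^{-2}\mu(B_{2r})+\alpha(B_{2r})\big).$$
At $\mu$-a.e. centre, differentiation of measures gives $\alpha(B_r)=O(\mu(B_r))$ and $\liminf_{r\to0}r^{-n}\mu(B_r)>0$. At such a centre, $\vartheta(r)=r^{1-n}\mu(B_r)$ satisfies
$$\vartheta(r/2)\le C_1\vartheta(r)^{1+\frac2{n-1}}$$
for all small $r$, with $C_1=C_1(n,W)$.

If $C_1\vartheta(r)^{2/(n-1)}\le1/4$ for one such $r$, then $\vartheta(2^{-i}r)\le4^{-i}\vartheta(r)$ for all $i$. This contradicts the positive lower $n$-density. So the lower $(n-1)$-density of $\mu$ is at least $c_0$ a.e., after decreasing $c_0$.

**Structure.** The trace of $I-A$ on each two-plane is at least $2\omega>0$, so its rank is at least $n-1$. The criterion gives $\mu=\theta\mathcal H^{n-1}\llcorner\Sigma$ with $\Sigma$ rectifiable and $\theta\ge c_0$.

Lemma 5.1, applied to the rows of $I-A$, gives $A\nu=\nu$. Thus $\Xi=A-\nu\otimes\nu$ is nonnegative, $\Xi\nu=0$, and
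$$\operatorname{tr}\Xi=1-2\omega\le1-c_0.\tag{5.3}$$
In particular $A\le I$. Taking $X=H$ in (5.2) gives $|H|^2\le\mathfrak a$.

**Stationary solutions.** Here $\alpha=0$, so $H=0$. Theorem 2 gives the uniform convergence off $\operatorname{spt}\mu$. It also gives $\mu(B_r(x))\ge cr^{n-1}$ for every $x\in\operatorname{spt}\mu$ and small $r$. Hence $\mathcal H^{n-1}\llcorner\operatorname{spt}\mu\le C\mu$, so $\Sigma$ and $\operatorname{spt}\mu$ agree up to an $\mathcal H^{n-1}$-null set. ∎

## 6. Proof of Theorem 4

By (4.2), the measures $\alpha_{j,t}\,dt$ are locally bounded. Moreover, $t\mapsto\int\varphi^2d\mu_{j,t}-C_\varphi t$ is nonincreasing for each spatial cutoff $\varphi$. Helly's theorem and a diagonal argument give $\mu_{j,t}\rightharpoonup\mu_t$ for all $t$. The map $t\mapsto\mu_t$ is weakly continuous outside a countable set.

Take space-time limits as in Section 5. We obtain $A,\omega,H,\alpha$ satisfying (5.1) and (5.2), with the spatial divergence. By (4.1),
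$$\partial_t\mu+\operatorname{div}(H\mu)=-\alpha.\tag{6.1}$$

**The phases and statement 4.** For every $\lambda>0$,
$$|\nabla_{x,t}\,d_a(u_j)|\le\sqrt{2W(u_j)}\,(|\nabla u_j|+|\partial_tu_j|)\le(1+\lambda)e_j+\frac{\varepsilon_j|\partial_tu_j|^2}{2\lambda}.$$
Since $W(u_j)\to0$ in $L^1$, $BV$ compactness gives $u_j\to\sum a\chi_a$ and $d_a(u_j)\to w_a=\sum_b\sigma_{ab}\chi_b$, as in [4]. Letting $\lambda\to\infty$ on $\mu$-null sets shows $|Dw_a|\ll\mu$.

The function $\chi_a$ is a Lipschitz function of $w_a$, so $\chi_a\in BV_{\rm loc}$ and $|D\chi_a|\ll\mu$. By (6.1) and Lemma 5.1 in $\mathbb R^{n+1}$, the field $(H,1)$ is tangent to the space-time reduced boundary of each phase. This is statement 4.

**Statement 1.** Theorem 2 gives locally uniform convergence off $\Gamma$, and $\operatorname{spt}\mu_t\subset\Gamma_t$. For $(x,t)\in\Gamma$ and small $r$, it gives
$$\mu\big(B_r(x)\times(t-r^2,t+r^2)\big)\ge cr^{n+1}.$$
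Let $U'\Subset U\Subset\Omega$. For small $r$, an $r$-separated subset of $\Gamma_t\cap U'$ then has at most $Cr^{-n-1}\int_{t-r^2}^{t+r^2}\mu_s(U)\,ds$ points. This proves statement 1. At continuity times it also proves $\mathcal H^{n-1}\llcorner\Gamma_t\le C\mu_t$.

**Statements 2 and 3.** By Fatou's lemma, for a.e. $t$ the measures $\alpha_{j,t}$ are locally bounded along a subsequence depending on $t$. Theorem 3 shows that $\mu_t$ is rectifiable with density at least $c_0$. By the preceding paragraph we can take $\Sigma=\Gamma_t$.

Relations (5.1) and (5.2) hold on a.e. time slice. Lemma 5.1 again gives $A=\nu\otimes\nu+\Xi$, formula (5.3), and $|H|^2\le\mathfrak a$. This proves statement 2.

For statement 3, test (4.1) with $\varphi$ on $(t_1,t_2)$ and use lower semicontinuity of the dissipation. The flux $F_j$ does not concentrate at $t_1$ or $t_2$, because $|F_j|^2\le2e_j\,\varepsilon_j|\partial_tu_j|^2$.

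**Statement 5.** For constant $X$ and $\lambda>0$,
$$|X\cdot\nabla d_a(u_j)|\le\lambda\frac{W(u_j)}{\varepsilon_j}+\frac{X\cdot M_jX}{2\lambda}.$$
Pass to the limit for rational $X$ and $\lambda$, and restrict to $I_{ab}(t)$. Approximating $X=\nu$ gives $\sigma_{ab}\le\theta(\lambda\omega+1/(2\lambda))$. Optimizing in $\lambda$ gives $\sigma_{ab}^2\le2\omega\theta^2$. Now use (5.3). ∎

## 7. Proof of Theorem 5

We use the relative energy of [14]. The additional point is that it controls $\Xi$.

Take any limit given by Theorem 4. Write $\mu_t=\mu_t^\circ+\mu_t'$, where $\mu_t^\circ=\sum\sigma_{ab}\mathcal H^{n-1}\llcorner I_{ab}(t)$. By statement 5, $\mu_t'\ge0$ and $\sigma_{ab}\operatorname{tr}\Xi\le2(\theta-\sigma_{ab})$ on $I_{ab}$. Hence
$$\int\operatorname{tr}\Xi\,d\mu^\circ_t\le2\mu'_t(\mathbb T^n).\tag{7.1}$$
On $I_{ab}$ orient $\nu$ from $a$ to $b$, and write $\zeta=(\zeta_a-\zeta_b)/\sigma_{ab}$ and $V=H\cdot\nu$. Define
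$$\mathcal R(t)=\mu_t(\mathbb T^n)-\sum_a\int\chi_a\operatorname{div}\zeta_a=\mu'_t(\mathbb T^n)+\int(1-\zeta\cdot\nu)\,d\mu^\circ_t\ge0 .$$

The energy identity gives $\|d_a(u_j(t))-d_a(u_j(0))\|_{L^1}\le C\sqrt t$, so $\chi_a$ attains the initial value $\bar\chi_a(\cdot,0)$. The energy identity, the initial hypothesis and statement 4 then give, for a.e. $t$,
$$\mathcal R(t)\le-\int_0^t\!\!\int\mathfrak a\,d\mu_s\,ds-\int_0^t\!\!\int(V\operatorname{div}\zeta+\partial_t\zeta\cdot\nu)\,d\mu^\circ_s\,ds.$$
Add the time integrals of the identities
$$0=\int\big((I-A):\nabla Y+H\cdot Y\big)\,d\mu_s,$$
$$0=-\int\nu\cdot\big(\zeta\operatorname{div}Y+(Y\cdot\nabla)\zeta-Y\operatorname{div}\zeta-(\zeta\cdot\nabla)Y\big)\,d\mu_s^\circ .$$
The first is (5.2). The second holds because the continuous field $\operatorname{div}(\zeta_a\otimes Y-Y\otimes\zeta_a)$ is divergence free for each $a$.

Since $\mathfrak a\ge|H|^2$, the total integrand against $\mu'$ is bounded above by a constant.

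Against $\mu^\circ$, use (5.2) with $X=V\nu+\frac12Y^{\rm tan}$. (In the plane, this refined dissipation bound appears in [10].) It gives
$$-\mathfrak a+H\cdot Y\le-V^2+V\,Y\cdot\nu+C\operatorname{tr}\Xi .$$
With $p=\nu-\zeta$, the total integrand against $\mu^\circ$ is therefore at most $C\operatorname{tr}\Xi$ plus
$$-(V-Y\cdot\nu)(V+\operatorname{div}\zeta)+(1-\zeta\cdot\nu)\operatorname{div}Y-\zeta\cdot D_t\zeta-p\cdot\big(D_t\zeta+(\nabla Y)^{\mathsf T}\zeta\big)-p\cdot(p\cdot\nabla)Y.$$
The first term is at most $\frac14(Y\cdot\nu+\operatorname{div}\zeta)^2$. By (1.3), the whole expression is at most
$$C(|p|^2+d^2+1-\zeta\cdot\nu)\le C(1-\zeta\cdot\nu).$$

With (7.1) we get $\mathcal R(t)\le C\int_0^t\mathcal R$, so $\mathcal R=0$ a.e. Thus $\mu_t=\mu_t^\circ$, and $I_{ab}(t)\subset\bar I_{ab}(t)$ up to null sets.

By statement 4, each $\chi_a$ is then locally constant in space-time away from the classical interfaces. The initial values give $\chi_a=\bar\chi_a$. The limit is unique, so the whole sequence converges. ∎

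## 8. Proof of Theorem 6

The potential satisfies (W), with wells $(\pm1,0)$. Let $(r,\phi)$ be polar coordinates in the $(x_1,x_2)$-plane and take $\varepsilon_j=1/j$. Consider *equivariant* maps $u=(v,w\exp(ij\phi))$, with $v,w$ real and independent of $\phi$. Their energy density is that of $(v,w)$ for the potential
$$W_k(v,w)=\tfrac14(1-v^2-w^2)^2+\tfrac12k^2w^2,\qquad k=k(r)=\sqrt{\tfrac14+r^{-2}} .$$
This is the classical Montonen–Sarker–Trullinger–Bishop potential, which separates in elliptic coordinates [5]. We verify what we need.

For $0<k^2<1/2$, the profile $U_k(s)=(\tanh ks,\sqrt{1-2k^2}\operatorname{sech}ks)$ has one-dimensional energy $\sigma(k)=2k-\frac43k^3$.

To see that this is optimal, put $c=\sqrt2k$. Let $s$ and $p$ be half the sum and half the difference of the distances from $(v,w)$ to $(\pm c,0)$. Then
$$|\nabla p|^2=\frac{c^2-p^2}{s^2-p^2},\qquad4W_k=\frac{(s^2-c^2)(1-s^2)^2+(c^2-p^2)(1-p^2)^2}{s^2-p^2}.$$
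So $\Phi_k=(p-p^3/3)/\sqrt2$ satisfies $|\nabla\Phi_k|\le\sqrt{2W_k}$, and its values at the wells differ by $\sigma(k)$.

For $r>2$ put $\varsigma(r)=\sigma(k(r))$. Then $\varsigma>5/6$ and $\varsigma'<0$. If equivariant maps converge in $L^1$ to $(2\chi-1,0)$, their limit energy satisfies
$$\mu\ge\varsigma(r)|\nabla\chi|\quad\text{in }\{r>2\}.\tag{8.1}$$
Indeed, on a small open set, freeze $k$ at its infimum and use $e\ge|\nabla(\Phi_k(v,w))|$.

**(a)** Choose $h$ with $h'=(r^2\varsigma^2-1)^{-1/2}$, and put $y=x_3-h(r)$. Let
$$\Omega=\{3<r<4,\ |y|<1\},\qquad\Omega'=\{\tfrac52<r<\tfrac92,\ |y|<2\},\qquad\chi_0=\mathbf 1_{\{y>0\}}.$$
Let $u_j^\circ$ be the equivariant map with $(v,w)=U_{k(r)}\big(jy/\sqrt{1+h'^2}\big)$. Its energy in $\Omega'$ converges to $\int_{\Omega'}\varsigma|\nabla\chi_0|$.

Let $u_j$ minimize the energy among equivariant maps equal to $u_j^\circ$ outside $\Omega$. Projection onto the unit ball does not increase the energy, so we can take $|u_j|\le1$. The reduced Euler–Lagrange equations are exactly the stationary system for $u_j$ in $\Omega$.

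Along a subsequence, $u_j\to(2\chi-1,0)$ with $\chi\in BV(\Omega')$ and $\chi=\chi_0$ outside $\Omega$. The field
$$X=r^{-1}\big(-\mathbf e_r+\sqrt{r^2\varsigma^2-1}\,\mathbf e_3\big)$$
is divergence free, is a positive multiple of $\nabla y$, and has $|X|=\varsigma$. Therefore, with all integrals over $\Omega'$,
$$\int X\cdot\nabla\chi\le\int\varsigma|\nabla\chi|\le\mu(\Omega')\le\int\varsigma|\nabla\chi_0|=\int X\cdot\nabla\chi_0=\int X\cdot\nabla\chi .$$
Equality holds throughout. So $\chi$ depends only on $y$, and hence $\chi=\chi_0$. Moreover $\mu=\varsigma\,\mathcal H^2\llcorner\{y=0\}$.

Up to sign, the mean curvature of $\{y=0\}$ is
$$\operatorname{div}(X/\varsigma)=\frac{\varsigma'}{r\varsigma^2}\ne0 .$$

**(b)** Take equivariant initial data with $(v,w)=U_{k(4)}(j(r-4))$, interpolated to equal the wells for $|r-4|\ge1$. The solutions remain equivariant and satisfy $|u_j|\le1$. The initial energies converge to $2\pi g(4)$, where $g(r)=r\varsigma(r)$.

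Suppose that a limit phase is the disc of radius $R(t)=\sqrt{16-2t}$ on some interval $(0,\tau)$. Statement 4 of Theorem 4 gives $|H|\ge1/R$ on its boundary. The energy identity, the bound $|H|^2\mu\le\alpha$ and (8.1) imply
$$g(R(t))+\int_0^t\frac{g(R(s))}{R(s)^2}\,ds\le g(4)\quad\text{for a.e. small }t.$$
Divide by $t$ and let $t\to0$. We get $g(4)\le4g'(4)$, that is, $\varsigma'(4)\ge0$. This is a contradiction. ∎

## 9. Proof of Theorem 7

Let $\xi=\frac\varepsilon2|\nabla u|^2-W(u)/\varepsilon$ be the discrepancy. By (5.3), $\xi_j\rightharpoonup(\operatorname{tr}\Xi)\mu\ge0$.

**Step 1: energy near the wells.** Let $0<\delta<1/10$. Let $g=W'$ on $\{|z|\ge1-\delta\}$, and interpolate linearly in between. Then $gW'\ge g^2$ everywhere. On $\{|z|>1-\delta\}$ we have $g'\ge1$ and $g^2\ge W$, while $g'\ge-2\delta$ on $\{|z|<1-\delta\}$.

Testing the definition of $f$ with $\varphi^2g(u)$ and using Young's inequality gives
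$$\int_{\{|u|\ge1-\delta\}}\varphi^2d\mu_u\le C\delta\int\varphi^2d\mu_u+C\varepsilon^2\mathcal Q(\varphi).\tag{9.1}$$

**Step 2: the discrepancy vanishes.** We use a compactness argument in the spirit of Chen [9]. Take $\varepsilon=1$. We claim that for each $\beta>0$ there is $R\ge3$ such that every $u\in C^2(B_R)$ satisfies
$$\int_{B_1}(\xi-\beta)_+\le\beta\int_{B_2}e+R\int_{B_R}f^2.\tag{9.2}$$

Testing with $\psi^4u$, for a cutoff $\psi$, gives the a priori bound $\int_{B_2}e\le C+C\int_{B_3}f^2$. Suppose that $u_i$ violates (9.2) with $R=i\to\infty$. The a priori bound then forces $\int_{B_i}f_i^2\to0$.

By that bound and Lemma 3.1, a subsequence converges in $H^1_{\rm loc}\cap L^3_{\rm loc}$ to an entire solution $u$ with uniformly bounded energy on unit balls. By Kato's inequality, $v=(|u|-1)_+$ satisfies $\Delta v\ge2v$. Its mollifications are bounded and satisfy the same inequality, so they vanish.

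Thus $|u|\le1$, and Modica's inequality for bounded entire solutions [24] gives $\xi\le0$. So the left side of (9.2) for $u_i$ tends to zero. Since (9.2) fails, $\int_{B_2}e_i\to0$ as well. But Sobolev's inequality and Lemma 3.1 give
$$\int_{B_1}(\xi_i-\beta)_+\le C_\beta\int_{B_1}|\nabla u_i|^{2+4/n}\le C_\beta\Big(\int_{B_2}(e_i+f_i^2)\Big)^{1+2/n}.$$
Hence (9.2) holds for large $i$. This contradiction proves the claim.

Rescale (9.2) and integrate over the centres. On $\{|u_j|<1-\delta\}$ we have $1/\varepsilon_j\le4\delta^{-2}e_j$. On the complement we use (9.1). For $U\Subset\Omega$ this gives
$$\limsup_j\int_U(\xi_j)_+\le C_U(\beta\delta^{-2}+\delta).$$
Let $\beta\to0$ and then $\delta\to0$. Since the weak limit of $\xi_j$ is nonnegative, we conclude that $\Xi=0$ and $\xi_j\to0$ in $L^1_{\rm loc}$.

**Step 3: blow-up.** At $\mu$-a.e. point there is a tangent plane, with density $\theta$, and $\alpha(B_r)=O(r^{n-1})$. Blow up at such a point and take a diagonal sequence. On a fixed large ball we obtain new maps with
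$$\varepsilon_j\to0,\qquad\alpha_j\to0,\qquad\mu_j\rightharpoonup\theta\,\mathcal H^{n-1}\llcorner\{x_n=0\}.$$
Write $x=(y,x_n)$. Theorem 3 and Step 2, applied to this sequence, show that $\xi_j$ and $\varepsilon_j|\nabla_yu_j|^2$ tend to zero in $L^1_{\rm loc}$.

Choose $\psi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and put $h_j(y)=\int\psi(x_n)e_j\,dx_n$. Then $h_j\rightharpoonup\theta$ as measures. The tangential components of (1.2) give
$$\nabla h_j=\operatorname{div}R_j+p_j,\qquad R_j,\,p_j\to0\ \text{in }L^1_{\rm loc}.$$
Here $(R_j)_{ik}=\int\psi\,(M_j)_{ik}\,dx_n$ and $(p_j)_i=\int\big(\psi\,(F_j)_i-\psi'(M_j)_{in}\big)\,dx_n$, for $i,k<n$.

It follows that $h_j\to\theta$ locally in measure, by the argument of Allard's strong constancy lemma [2]. Indeed, for a cutoff $\chi(y)$,
$$\chi(h_j-\theta)=\Delta^{-1}\operatorname{div}\operatorname{div}(\chi R_j)+\Delta^{-1}\operatorname{div}\big(\chi p_j-R_j\nabla\chi+(h_j-\theta)\nabla\chi\big).$$
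The first term tends to zero in weak $L^1$ by the Calderón–Zygmund theorem. In the second, a locally integrable kernel is convolved with measures that are bounded, have fixed compact support and tend weakly to zero. So the second term tends to zero in $L^1_{\rm loc}$.

**Step 4: integrality.** Fix $\delta$. By Step 3, (3.2), (9.1) and Chebyshev's inequality, we can choose $y_j$ in the unit cube so that $U_j(s)=u_j(y_j,\varepsilon_js)$, for $|s|<2/\varepsilon_j$, has the following properties:

- its one-dimensional energy tends to $\theta$, and its energy on $\{|s|\ge1/\varepsilon_j\}$ tends to zero;
- $\int|\tfrac12U_j'^2-W(U_j)|\to0$ and $\int|U_j''|^2\le C$;
- its energy on $\{|U_j|\ge1-\delta\}$ is at most $C\delta$ for large $j$.

Here $C$ does not depend on $\delta$.

These bounds make $U_j$ and $U_j'$ uniformly bounded and uniformly equicontinuous. Hence $\frac12U_j'^2-W(U_j)\to0$ uniformly, and $W(U_j)\to0$ at both ends of the interval.

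For large $j$, therefore, $U_j'\ne0$ on $\{|U_j|<1-\delta\}$. Each component of this set is a full monotone passage between $-1+\delta$ and $1-\delta$. The energy on this set equals
$$\int_{\{|U_j|<1-\delta\}}\sqrt{2W(U_j)}\,|U_j'|+o(1)=N_j\sigma_\delta+o(1),\qquad\sigma_\delta=\int_{-1+\delta}^{1-\delta}\sqrt{2W},$$
with $N_j$ an integer. Thus $\operatorname{dist}(\theta,\sigma_\delta\mathbb Z)\le C\delta$. Letting $\delta\to0$ gives $\theta\in\sigma\mathbb N$.

**Step 5: the lower bound.** We may assume that the lower limit is finite and is attained along our subsequence. The Modica–Mortola bound gives $\mu\ge\sigma\mathcal H^{n-1}\llcorner(\partial E\cap\Omega)$.

By Menne's theorem [23], an integral varifold with locally bounded first variation is covered, up to a null set, by countably many $C^2$ submanifolds, and its mean curvature agrees a.e. with theirs. Applied to $\mu/\sigma$, this gives $H=H_{\partial E}$ a.e. on $\partial E\cap\Omega$. The inequality $|H|^2\mu\le\alpha$ completes the proof. ∎

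The same conclusion holds for $u_j\in H^2_{\rm loc}$. Finite $\alpha_j$ then implies $u_j\in L^6_{\rm loc}$, and one can mollify on compact subsets.
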